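# When is the Gieseker–Petri locus a divisor?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Petri locus $GP^r_{g,d}\subset\mathcal M_g$ has pure codimension one whenever $r\ge1$, $d\le g-1$ and $\rho(g,r,d)\ge0$. Using K3 surfaces whose polarization has a unique decomposition, we also construct components of the Gieseker–Petri locus $GP_g$ of codimension asymptotic to $\sqrt{g/2}$, which is the largest possible. As a consequence, $GP_g$ has pure codimension one exactly for $g\le17$ and for twenty further genera, the largest being $119$.

## 1. Introduction

We work over $\mathbb C$, with $g\ge3$. For a line bundle $B$ on a smooth curve $C$ of genus $g$, put $B^\dagger=\omega_C\otimes B^{-1}$. The *Petri map* is the multiplication map
$$\mu_B:H^0(B)\otimes H^0(B^\dagger)\to H^0(\omega_C).$$
The *Gieseker–Petri locus* $GP_g\subset\mathcal M_g$ consists of the curves on which some $\mu_B$ is not injective. It is a proper closed subset by Gieseker's theorem [Gi].

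By Serre duality, $GP_g$ is the finite union, over $r\ge1$ and $d\le g-1$, of the closed sets
$$GP^r_{g,d}=\{[C]:\ \mu_B|_{V\otimes H^0(B^\dagger)}\text{ is not injective for some }(B,V)\in G^r_d(C)\}.$$
We write
$$a=r+1,\qquad b=g-d+r,\qquad \rho=\rho(g,r,d)=g-ab,$$
so that $2\le a\le b$. If $\rho\ge0$, then $GP^r_{g,d}$ is the locus where $G^r_d(C)$ fails to be smooth of dimension $\rho$. If $\rho<0$, it is the Brill–Noether locus $\mathcal M^r_{g,d}$, all of whose components have codimension at most $-\rho$ by Steffen's theorem [St].

### Previous results

It was conjectured that $GP_g$ has pure codimension one [CFM, Conjecture 1.2]. Castorena proved this for $g\le8$ (see [Ca]) and Lelli-Chiesa for $g\le13$ [LC1]. Lelli-Chiesa then disproved it in genus $18$, by showing that $\mathcal M^3_{18,16}$ is a component of codimension two [LC2]. She suggested that there should be counterexamples in infinitely many genera. To my knowledge, no other genus $g\ge14$ has been decided.

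For $\rho\ge0$, Bruno and Sernesi [BS] conjectured that $GP^r_{g,d}$ itself has pure codimension one. They proved this away from $\mathcal M^{r+1}_{g,d}$, which gives information only when $\rho(g,r+1,d)<0$. Farkas [Fa] showed that there is always at least one divisorial component. The problem is stated as open in [LC2], where the known cases are listed as $\rho=0$ and $(r,d)=(1,g-1)$.

### New results

We settle both problems.

**Theorem A.** *If $r\ge1$, $d\le g-1$ and $\rho(g,r,d)\ge0$, then $GP^r_{g,d}$ has pure codimension one in $\mathcal M_g$.*

Call a pair $(r,d)$ **admissible** in genus $g$ if
$$2\le-\rho(g,r,d)\le\min\{r-1,\ g-d\}.$$

**Theorem B.**

1. *Every irreducible component of $GP_g$ of codimension at least two is a component of $\mathcal M^r_{g,d}$ for an admissible pair $(r,d)$.*
2. *For every admissible pair there are a curve $C$ and a complete $g^r_d$, say $A$, such that $A$ and $A^\dagger$ are the only line bundles on $C$ with non-injective Petri map. Near $[C]$, the loci $GP_g$ and $\mathcal M^r_{g,d}$ coincide and have codimension exactly $-\rho(g,r,d)$.*

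**Corollary C.** *The locus $GP_g$ has pure codimension one if and only if $g\le17$ or*
$$g\in\{19,20,21,23,24,25,27,29,31,35,36,39,41,44,49,55,59,65,71,119\}.$$

**Corollary D.** *Let $c(g)$ be the largest codimension of a component of $GP_g$. For every genus not listed in Corollary C, $c(g)$ is the maximum of $-\rho$ over all admissible pairs, and $c(g)\le\sqrt{g/2}-1$. Equality holds for $g=2n^2$ with $n\ge3$, and $c(g)\sim\sqrt{g/2}$ as $g\to\infty$.*

### Methods

The construction in Theorem B rests on the idea of *decomposition rigidity*, which Auel, Haburcak and Knutsen [AHK] introduced to determine the maximal Brill–Noether loci. If the polarization of a K3 surface decomposes in only one way, then every non-simple Lazarsfeld–Mukai bundle breaks into two pieces with known determinants. They use this to exclude linear series with $\rho<0$. We use it to control the Petri maps of all linear series, in all ranks at once.

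From [LC2] we take three devices: slope stability for an auxiliary polarization, parameter counts for split bundles, and the use of tensors of non-maximal rank.

For Theorem A, we follow [St] and [BS] in exploiting the ampleness theorem of Fulton and Lazarsfeld. The new step is to work on a conormal space, which stays proper where $h^0$ jumps, and to exclude its vertical components using Grothendieck's connectedness theorem.

## 2. Proof of Theorem A

Fix $(g,r,d)$ as in the theorem. The locus is nonempty, because hyperelliptic curves have $\dim W^r_d=d-2r>\rho$.

### 2.1. The conormal space

The statement is local on $\mathcal M_g$. Let $T$ be a smooth irreducible affine variety of dimension $n=3g-3$, étale over the moduli stack. We may assume that the family of curves over $T$ has a section and trivial Hodge bundle. Let $J\to T$ be the relative $\operatorname{Pic}^d$, and let $\mathcal W\subset J$ be the relative $W^r_d$.

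The usual construction [ACGH, IV.3] gives a map $\gamma:\mathcal E\to\mathcal F$ of vector bundles on $J$, of ranks $e>a$ and $f=e+b-a\ge e$. At $x=(t,B)$ its kernel is $H^0(B)$ and its cokernel is $H^1(B)$. We use three standard facts.

* **(F1)** The bundle $\mathcal E^*\otimes\mathcal F$ is ample on every fibre $J_t$ ([FL1], [ACGH, VII.2]).
* **(F2)** Every fibre $\mathcal W_t$ is nonempty, and it is connected if $\rho>0$ [FL1].
* **(F3)** The derivative of $\gamma$ along $\xi\in T_xJ_t=H^1(\mathcal O_{C_t})$ induces, up to sign, the cup product $\xi:H^0(B)\to H^1(B)$ [ACGH, IV.4].

In the total space of $\mathcal Hom(\mathcal F,\mathcal E)$, consider the reduced closed subset
$$\Lambda=\{(x,\phi):\ x\in\mathcal W,\ \ \gamma_x\phi=0,\ \ \phi\gamma_x=0,\ \ \operatorname{rk}\phi\le a\}.$$
Its fibre over $(t,B)\in\mathcal W$ is the set of tensors of rank at most $a$ in $H^0(B)\otimes H^0(B^\dagger)$. This set is the union of the spaces $V\otimes H^0(B^\dagger)$ with $\dim V=a$.

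By (F3), we have $\langle\mu_B(\phi),\xi\rangle=\pm\operatorname{tr}(\phi\circ d\gamma_x(\xi))$ in local trivializations. So the $g$ coordinates of $\mu_B(\phi)$ are regular functions on $\Lambda$, homogeneous of degree one in $\phi$. They define sections $s_1,\dots,s_g$ of $\mathcal O(1)$ on the space $\mathbb P\Lambda$ of lines in $\Lambda$. By (F1), $\mathcal O(1)$ is ample relative to $T$.

The preimage $\Sigma\subset T$ of $GP^r_{g,d}$ is the image of $\{s_1=\dots=s_g=0\}$. It is therefore closed, and $\Sigma\ne T$ by [Gi].

**Lemma 2.1.** *Every component of $\Lambda$ has dimension at least $n+g$. Suppose $\Lambda=\Lambda'\cup\Lambda''$, where $\Lambda'$ and $\Lambda''$ are unions of components. Then $\Lambda'\cap\Lambda''$ is empty or has dimension at least $n+g-1$.*

*Proof.* Let $Z$ be the variety of pairs of linear maps $u:\mathbb C^e\to\mathbb C^f$ and $\phi:\mathbb C^f\to\mathbb C^e$ such that
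$$u\phi=0,\qquad \phi u=0,\qquad \operatorname{rk}u\le e-a,\qquad \operatorname{rk}\phi\le a.$$
Let $\widetilde Z$ parametrize such pairs together with subspaces $V\subset\mathbb C^e$ and $U\subset\mathbb C^f$, of dimensions $a$ and $e-a$, satisfying
$$\operatorname{im}\phi\subset V\subset\ker u,\qquad \operatorname{im}u\subset U\subset\ker\phi.$$
Then $\widetilde Z$ is a vector bundle over a product of Grassmannians, with fibre $\operatorname{Hom}(\mathbb C^e/V,U)\oplus\operatorname{Hom}(\mathbb C^f/U,V)$. So it is smooth and irreducible of dimension
$$a(e-a)+b(e-a)+(e-a)^2+ab=ef.$$

The map $\widetilde Z\to Z$ is proper. Its fibres are products of Grassmannians, and they are nonempty because $e\le f$. They are single points where $\operatorname{rk}u=e-a$. Hence $Z$ is irreducible of dimension $ef$. The map factors through a surjection onto the normalization $Z^\nu$ and has connected fibres, so $Z^\nu\to Z$ is finite and bijective.

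Let $J^\circ\subset J$ be an open set on which $\mathcal E$ and $\mathcal F$ are trivial. Then $\Lambda|_{J^\circ}$ is homeomorphic to the subset of $J^\circ\times Z^\nu$ defined by the $ef$ equations $u=\gamma_x$. The ambient variety is normal of dimension $n+g+ef$. This proves the first claim.

The completed local rings of a normal variety are domains. Grothendieck's connectedness theorem ([SGA2, XIII.2.1], [FOV, §3.1]) says that the zero set of $c$ non-units in a complete Noetherian local domain of dimension $N$ cannot be disconnected by removing a closed subset of dimension less than $N-c-1$. Applying this at a point of $\Lambda'\cap\Lambda''$ proves the second claim. ∎

The next lemma is in the spirit of Steffen's principal ideal theorem.

**Lemma 2.2.** *Let $\pi:P\to T$ be projective, where $P$ is an irreducible variety of dimension at least $n+g-1$. Let $s_1,\dots,s_g$ be sections of a relatively ample line bundle $\mathcal O(1)$. Suppose their common zeros lie over a closed set $\Sigma$ of codimension at least two, and that $\pi(P)\not\subset\Sigma$. Then they have no common zero, and every fibre of $\pi$ has dimension at most $g-1$.*

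*Proof.* Put $T^\circ=T\setminus\Sigma$. The sections define a morphism $\pi^{-1}(T^\circ)\to T^\circ\times\mathbb P^{g-1}$. It is finite by ampleness, and hence surjective for dimension reasons.

Let $u\in H^0(P,\mathcal O(j))$ with $j>0$. Since $T^\circ\times\mathbb P^{g-1}$ is normal, the characteristic polynomial of $u$ has coefficients $c_i\in H^0(T^\circ\times\mathbb P^{g-1},\mathcal O(ij))$. These are homogeneous polynomials of positive degree with coefficients in $\mathcal O(T^\circ)=\mathcal O(T)$. Thus the relation
$$u^N+c_1(s_1,\dots,s_g)u^{N-1}+\dots+c_N(s_1,\dots,s_g)=0$$
holds on all of $P$. It follows that $u$ vanishes at every common zero of the $s_i$.

Since $T$ is affine, $\mathcal O(j)$ is globally generated for $j\gg0$. So there is no common zero, and $P\to T\times\mathbb P^{g-1}$ is a finite morphism. ∎

### 2.2. End of the proof

Suppose $\Sigma$ has a component of codimension at least two. After shrinking $T$, we may assume that $\Sigma$ itself is nonempty and has codimension at least two.

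Let $\Lambda''$ be the union of the components of $\Lambda$ that lie over $\Sigma$, and let $\Lambda'$ be the union of the others. Every component is invariant under scaling of $\phi$. No component lies in the zero section $\mathcal W$, since $\dim\mathcal W<n+g$.

By Lemma 2.1, we may apply Lemma 2.2 to each component of $\mathbb P\Lambda'$. So the $s_i$ have no common zero on $\mathbb P\Lambda'$, and $\dim\Lambda'_t\le g$ for every $t$. The first assertion shows that $\Lambda''_t\neq\emptyset$ for $t\in\Sigma$. The second gives
$$\dim(\Lambda'\cap\Lambda'')\le n-2+g.$$
By Lemma 2.1, $\Lambda'$ and $\Lambda''$ are disjoint.

Intersecting with the zero section gives a decomposition $\mathcal W=\mathcal W'\sqcup\mathcal W''$ into closed subsets. The image of $\mathcal W''$ in $T$ is $\Sigma$. The image of $\mathcal W'$ is closed and contains $T\setminus\Sigma$ by (F2), so it is all of $T$. Thus $\mathcal W_t$ is disconnected for $t\in\Sigma$. If $\rho>0$, this contradicts (F2).

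Now let $\rho=0$. Let $\Omega\subset\mathcal Hom(\mathcal E,\mathcal F)$ be the variety of maps of rank at most $e-a$. It has codimension $ab=g$. Its refined intersection with the section $\gamma$ is a class
$$\gamma^![\Omega]=\eta'+\eta''\in A_n(\mathcal W')\oplus A_n(\mathcal W'').$$
The class $\eta''$ pushes forward to zero in $A_n(T)$. Hence its specialization $t^!\eta''$ at a point $t\in\Sigma$ has degree zero [Fu, Theorem 6.2].

On the other hand, by commutativity of Gysin maps [Fu, Theorem 6.4], $t^!\eta''$ is the part of $\gamma_t^![\Omega_t]$ supported on $\mathcal W''_t$. By definition, this is the intersection of the zero section of $(\mathcal E^*\otimes\mathcal F)|_{\mathcal W''_t}$ with a nonempty normal cone of pure dimension $ef$. In an ample vector bundle on a projective scheme, a cone whose dimension equals the rank has positive intersection number with the zero section [FL2]. By (F1), this is a contradiction. Theorem A is proved. ∎

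## 3. Proof of Theorem B(1)

Let $\mathcal D$ be the union of the loci $GP^r_{g,d}$ with $r\ge1$, $d\le g-1$ and $\rho\ge-1$. By Theorem A and Steffen's theorem, $\mathcal D$ has pure codimension one. It suffices to show that every $[C]\in GP_g\setminus\mathcal D$ lies in $\mathcal M^r_{g,d}$ for an admissible pair.

Choose $B$ on $C$ with $\mu_B$ non-injective and with $h^0(B)h^1(B)$ minimal. Replacing $B$ by $B^\dagger$ if necessary, assume $d=\deg B\le g-1$. Put
$$a=r+1=h^0(B),\qquad b=h^1(B),\qquad k=ab-g.$$
Then $\dim\ker\mu_B\ge k$, and $k\ge2$ because $[C]\notin\mathcal D$.

For a general point $p$, the bundle $B(p)$ has $h^0=a$ and $h^1=b-1$. Its Petri map is injective by minimality, so
$$a(b-1)\le g.\tag{1}$$

*We have $k\le b-a+1$* (compare [LC2, §2]). The tensors of rank at most $a-1$ have codimension $b-a+1$. If $k>b-a+1$, then $\ker\mu_B$ contains a nonzero such tensor. Its rank is at least two, so $r\ge2$ and $[C]\in GP^{r-1}_{g,d}$. By (1), $\rho(g,r-1,d)=g-(a-1)(b-1)\ge0$. Hence $[C]\in\mathcal D$, a contradiction.

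In particular $b>a$, that is, $d\le g-2$.

*We have $k\le a-2$.* Let $R_B=\ker(H^0(B)\otimes\mathcal O_C\to B)$, so that $\ker\mu_B=H^0(R_B\otimes B^\dagger)$. The bundle $R_B\otimes B^\dagger$ has rank $a-1$ and degree at least $(a-1)(2g-2-d)-d>0$. If $k\ge a-1$, some nonzero section of it vanishes at some point $p$, since otherwise the bundle would be trivial. This section is an element of $\ker\mu_B$ lying in $H^0(B)\otimes H^0(B^\dagger(-p))$.

So the series $(B(p),H^0(B))$ puts $[C]$ in $GP^r_{g,d+1}$. By (1), this locus lies in $\mathcal D$, a contradiction.

Since $a-2=r-1$ and $b-a+1=g-d$, the pair $(r,d)$ is admissible. ∎

## 4. The K3 surface

In §§4–6 we fix an admissible pair and put $k=ab-g$, $\alpha=a-2$ and $\beta=b-2$. Admissibility reads
$$2\le k\le\alpha,\qquad k\le\beta-\alpha+1.\tag{2}$$
In particular $2\le\alpha<\beta$. Put $m=\alpha\beta+\alpha+\beta+3-k$.

**Proposition 4.1.** *There is a K3 surface $S$ with $\operatorname{Pic}S=\mathbb ZL\oplus\mathbb ZM$, where $L$ and $M$ are ample and*
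$$L^2=2\alpha,\qquad M^2=2\beta,\qquad L\cdot M=m,$$
*which has the following property.*

**(G)** *If $\phi=\sum v_i\otimes w_i\in H^0(L)\otimes H^0(M)$ satisfies $\sum v_iw_i=0$ and $\sum w_i\,dv_i=0$ in local trivializations, then $\phi=0$.*

*Proof.* We verify (G) on an elliptic surface and then deform.

*The elliptic surface.* Put $c=a-k>0$ and $\nu=\beta(\beta+c)$. Consider the lattice with basis $\Gamma,E,\zeta$ and
$$\Gamma^2=-2,\quad\Gamma\cdot E=1,\quad E^2=0,\quad\zeta^2=-2\nu,\quad\zeta\cdot\Gamma=\zeta\cdot E=0.$$
It is even of signature $(1,2)$, so it is the Picard lattice of a K3 surface $S_0$ [Mo, Corollary 2.9].

After applying reflections and a sign, $E$ is nef, and so it is the fibre class of an elliptic fibration $\psi:S_0\to\mathbb P^1$ [Hu, Chapters 2 and 8]. The lattice $E^\perp=\mathbb ZE\oplus\mathbb Z\zeta$ has no $(-2)$-class, so all fibres are irreducible. The class $\Gamma$ is effective, hence is a section plus $j$ fibres. Since $\Gamma^2=-2$, we have $j=0$.

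Put $E'=\beta\Gamma+(2\beta+c)E+\zeta$. Then $E'^2=0$, $E'\cdot E=\beta$ and $E'\cdot\Gamma=c$. In particular $E'$ is effective.

We claim that $E'$ is nef. Otherwise there is a $(-2)$-curve $\Delta=x\Gamma+yE+z\zeta$ with $\Delta\cdot E'<0$, where $x=\Delta\cdot E>0$. The class $\beta\Delta-xE'$ lies in $E^\perp$, and computing its square in two ways gives
$$\nu(\beta z-x)^2=\beta^2+\beta x\,(\Delta\cdot E')<\beta^2<\nu.$$
So $x=\beta z$ and $z(\Delta\cdot E')=-1$. Thus $z=1$ and $\Delta=E'+jE$ for some integer $j$. But then $\Delta^2=2j\beta\ne-2$. This proves the claim.

Set
$$L=\Gamma+(a-1)E,\qquad M=E+E'.$$
These classes have the required intersection numbers. They meet every curve positively (note that $L\cdot\Gamma=a-3>0$), so they are ample. They span a primitive sublattice, since $L,M,E$ is a basis. Also $H^0(M-2E)=0$, because $(M-2E)\cdot E'=-\beta<0$.

*Property (G) on $S_0$.* Since $h^0(L)=a$, we have $H^0(L)=\gamma_0\cdot\psi^*H^0(\mathcal O_{\mathbb P^1}(a-1))$, where $\gamma_0$ is an equation of $\Gamma$. So $\phi$ may be viewed as a section of $\mathcal O(a-1)\boxtimes M$ on $\mathbb P^1\times S_0$.

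The two equations in (G) imply that this section, and its derivative in the $\mathbb P^1$ direction, vanish along the graph of $\psi$. So the section vanishes doubly along the graph, which is a divisor of class $\mathcal O(1)\boxtimes E$. Hence $\phi$ comes from $H^0(\mathcal O(a-3))\otimes H^0(M-2E)=0$.

*Deformation.* Property (G) says that $H^0(S\times S,(L\boxtimes M)\otimes\mathcal I^2)=0$, where $\mathcal I$ is the ideal of the diagonal. This condition is open in families, and so is ampleness. A very general small deformation of $(S_0,L,M)$ has Picard group $\mathbb ZL\oplus\mathbb ZM$, and is the required surface. ∎

Fix such a surface $S$ and put $H=L+M$. Then $H^2=2g-2$ and $H\cdot L=d$. For classes on $S$, define
$$\deg(xL+yM)=x+y.$$
Up to the positive factor $m^2-4\alpha\beta$, this is the intersection number with the ample class $(m-2\beta)L+(m-2\alpha)M$. So every nonzero effective class has degree at least one. Stability will always mean slope stability for this degree.

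**Lemma 4.2 (decomposition rigidity).** *The only effective classes of degree one are $L$ and $M$. Hence $H=L+M$ is the only decomposition of $H$ into nonzero effective classes, and all members of $|L|$ and $|M|$ are integral.*

*Proof.* An effective divisor of degree one is integral, so its square is at least $-2$. A class $D\ne L,M$ of degree one has the form $\pm(xL-yM)$ with $x,y\ge1$ and $|x-y|=1$. Then $y\le\alpha x$ and $x\le\beta y$, so $(\alpha x-y)(x-\beta y)\le0$. Therefore
$$D^2/2=\alpha x^2+\beta y^2-mxy\le(\alpha\beta+1-m)xy\le-2,$$
and $D$ is not effective. ∎

The systems $|L|$ and $|M|$ thus have no fixed components, so they are base point free [SD, Corollary 3.2].

For a smooth curve $C\in|H|$, put $A=L|_C$, so that $A^\dagger=M|_C$. Kodaira vanishing gives $H^0(A)=H^0(L)$ and $H^0(A^\dagger)=H^0(M)$, of dimensions $a$ and $b$. So $A$ is a complete base point free $g^r_d$.

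## 5. Sheaves of small degree

For a torsion-free sheaf $G$ on $S$, put
$$q(G)=-\operatorname{ch}_2(G),\qquad s(G)=\chi(G)-\operatorname{rk}G=\operatorname{rk}G-q(G).$$
By Mukai [Mu], the moduli space of stable sheaves is smooth at a stable sheaf $G$, of dimension
$$c_1(G)^2+2-2\operatorname{rk}(G)\,s(G)\ \ge\ 0.\tag{3}$$

Call a nonzero sheaf **negative** if it embeds in a locally free subsheaf $K$ of a trivial bundle with $H^0(K)=0$.

**Lemma 5.1.** *Let $G$ be negative.*

1. *The class $-c_1(G)$ is effective and nonzero. In particular $\deg G\le-1$.*
2. *If $\deg G=-1$, then $G$ is stable.*
3. *If $G'\subset G$ both have degree $-1$ and $G/G'$ is nonzero and torsion-free, then $G/G'$ is semistable of degree zero.*

*Proof.* Let $n=\operatorname{rk}G$. We have $G^{**}\subset K$, and a general projection of the trivial bundle embeds $G^{**}$ in $\mathcal O_S^n$. The determinant of this map vanishes on a divisor of class $-c_1(G)$. If that divisor were zero, then $G^{**}$ would be trivial, contradicting $H^0(K)=0$. This proves the first statement. The other two follow by applying it to subsheaves of $G$. ∎

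**Lemma 5.2.** *Let $N$ be a semistable torsion-free sheaf with $c_1(N)=\pm(L-M)$.*

1. *We have $q(N)>2\alpha$.*
2. *If $\operatorname{rk}N\le\alpha$ and $q(N)\le\alpha+\beta$, then both inequalities are equalities.*

*Proof.* We have $(L-M)^2=-2(\alpha\beta+3-k)$. Filter $N$ with stable torsion-free factors $N_i$ of degree zero. Write $n_i=\operatorname{rk}N_i$ and $c_1(N_i)=j_i(L-M)$. Inequality (3) becomes
$$n_i\bigl(q(N_i)-n_i\bigr)\ge j_i^2(\alpha\beta+3-k)-1.$$
In particular every $q(N_i)$ is nonnegative, so $q(N_i)\le q(N)$. Some $j_i$ is nonzero. Hence there is an integer $n$ with $1\le n\le\operatorname{rk}N$ and
$$n\bigl(q(N)-n\bigr)>\alpha\beta-k.\tag{4}$$

Consider the following three cases.

* If $q(N)\le2\alpha$, the left side of (4) is at most $\alpha^2\le\alpha\beta-\alpha$.
* If $n\le\alpha$ and $q(N)\le\alpha+\beta-1$, it is at most $\alpha(\beta-1)=\alpha\beta-\alpha$.
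* If $n\le\alpha-1$ and $q(N)\le\alpha+\beta$, it is at most $(\alpha-1)(\beta+1)=\alpha\beta-(\beta-\alpha+1)$.

By (2), each case contradicts (4). ∎

## 6. Proof of Theorem B(2)

### 6.1. The kernel of $\mu_A$

Call a tensor $\phi\in H^0(L)\otimes H^0(M)$ **degenerate** if it has rank less than $a$, or if it lies in $H^0(L)\otimes H^0(M\otimes\mathcal I_p)$ for some $p\in S$.

**Proposition 6.1.** *For general $C\in|H|$, the kernel of $\mu_A$ contains no nonzero degenerate tensor.*

*Proof.* Let $\mu_S:H^0(L)\otimes H^0(M)\to H^0(H)$ be multiplication, and let $\tau$ be an equation of $C$. Then $\ker\mu_A=\mu_S^{-1}(\mathbb C\tau)$.

By (2), the degenerate tensors form a cone of dimension at most
$$\max\{ab-(b-a+1),\ a(b-1)+2\}\le ab-k=g.$$
Since $h^0(H)=g+1$, a general $\tau$ is not in the image of this cone. It remains to show that a nonzero $\phi\in\ker\mu_S$ is not degenerate.

Write $\phi=\sum_{i=1}^tv_i\otimes w_i$ with $t=\operatorname{rk}\phi$, so that $2\le t\le a$. This gives a complex
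$$M^{-1}\xrightarrow{\ w\ }\mathcal O_S^t\xrightarrow{\ v\ }L.$$
By Lemma 4.2, both $v$ and $w$ vanish only on finite sets. The sheaf $K=\ker v$ is locally free with $H^0(K)=0$ and $c_1(K)=-L$. The quotient $N=K/M^{-1}$ is torsion-free with $c_1(N)=M-L\neq0$. By Lemma 5.1, $N$ is semistable, and hence so is $N^{**}$.

Write $\operatorname{im}v=L\otimes\mathcal I_Y$. Then $\operatorname{rk}N^{**}=t-2\le\alpha$, and
$$q(N^{**})=\alpha+\beta-\operatorname{length}(Y)-\operatorname{length}(N^{**}/N).$$
Lemma 5.2(2) shows that $t=a$, that $Y=\emptyset$, and that $N$ is locally free. So $M^{-1}\subset K\subset\mathcal O_S^a$ are subbundles, and $w$ vanishes nowhere. Thus $\phi$ is not degenerate. ∎

### 6.2. Base point free line bundles

**Proposition 6.2.** *Let $C\in|H|$ be general. Let $B$ be a base point free line bundle on $C$ with $h^0(B)\le h^1(B)$ and with $\mu_B$ non-injective. Then $B\cong A$.*

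*Proof.* Put $V=H^0(B)$. Define the dual Lazarsfeld–Mukai bundle $F$ by
$$0\to F\to V\otimes\mathcal O_S\to B\to0.\tag{5}$$
It is locally free, and it satisfies
$$c_1(F)=-H,\qquad H^0(F)=H^1(F)=0,\qquad \operatorname{rk}F=h^0(B),\qquad s(F)=h^1(B).$$

**Step 1: $F$ is not simple.** This is due to Lazarsfeld [La] and Pareschi [Pa]. We include a short proof.

Let $\mathcal Q$ be the open subscheme of the Quot scheme of $V\otimes\mathcal O_S$ parametrizing line bundles, of the same degree as $B$, on smooth curves of $|H|$. Stratify $\mathcal Q_{\rm red}$ into smooth varieties and apply generic smoothness. Since $C$ is general, the support map $\mathcal Q\to|H|$ is surjective on tangent spaces at every point over $C$. Only finitely many values of $h^0(B)$ and $h^1(B)$ occur, so one general $C$ works for every $B$.

The tangent space to $\mathcal Q$ at (5) is $H^0(F^*\otimes B)$. The kernel of the differential contains $H^0(R_B^*\otimes B)$, the tangent space to the Quot scheme on $C$, where $R_B$ is as in §3. Thus
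$$h^0(F^*\otimes B)\ge g+h^0(R_B^*\otimes B).$$
Riemann–Roch on $C$ gives $\chi(F^*\otimes B)=\chi(R_B^*\otimes B)+g-1$. Hence
$$h^1(F^*\otimes B)\ge1+h^1(R_B^*\otimes B)=1+\dim\ker\mu_B\ge2.$$
Now tensor (5) with $F^*$ and use $H^1(F^*)=H^2(F^*)=0$. This identifies $H^1(F^*\otimes B)$ with $H^2(F^*\otimes F)=\operatorname{End}(F)^*$. So $\dim\operatorname{End}F\ge2$.

**Step 2: the two pieces.** Consider any exact sequence
$$0\to F_1\to F\to F_2\to0$$
in which $F_1$ and $F_2$ are nonzero and $F_2$ embeds in $F$. Then $F_1$ is locally free, and both $F_i$ are negative. Put
$$D_i=-c_1(F_i),\qquad r_i=\operatorname{rk}F_i,\qquad s_i=s(F_i).$$
Lemmas 4.2 and 5.1 show that $\{D_1,D_2\}=\{L,M\}$ and that both $F_i$ are stable. By (3) and the hypothesis on $B$,
$$r_is_i\le D_i^2/2+1,\qquad r_1+r_2\le s_1+s_2.\tag{6}$$

We claim two further facts:

* **(i)** $s_1\ge1$;
* **(ii)** if $D_1=L$, $r_1=\alpha+1$ and $r_2=1$, then $B\cong A$.

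Let $Q=(V\otimes\mathcal O_S)/F_1$, which sits in an exact sequence $0\to F_2\to Q\to B\to0$. The torsion of $Q$ embeds in $B$. If it were nonzero, then $Q$ modulo torsion would be a globally generated torsion-free sheaf with $c_1=D_1-H=-D_2$, which is impossible. So $Q$ is torsion-free.

It follows that $F_1^*$ is globally generated off a finite set. Since $c_1(F_1)\neq0$, this forces $h^0(F_1^*)\ge r_1+1$. Also $H^0(F_1)=0$, and $H^1(F_1)=0$ because $H^0(F_2)=H^1(F)=0$. Hence $r_1+s_1=\chi(F_1)=h^0(F_1^*)$, which proves (i).

In the situation of (ii), $Q=L\otimes\mathcal I_Y$ for a finite scheme $Y$. Since $Q$ surjects onto $B$, we have $B\cong A(-Y')$ for an effective divisor $Y'$ on $C$. But $h^0(B)=a=h^0(A)$ and $A$ is base point free, so $Y'=0$. This proves (ii).

**Step 3: $F$ indecomposable.** In this case $\operatorname{End}F$ is a local algebra of dimension at least two. So there is an endomorphism $\varphi\ne0$ with $\varphi^2=0$. Apply Step 2 to $F_1=\ker\varphi$ and $F_2=\operatorname{im}\varphi\subset F_1$.

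Let $G$ be the saturation of $F_2$ in $F_1$. It is negative, so $\deg G\le-1=\deg F_2$. Hence $G/F_2$ has finite length and $s(G)\ge s_2$. Moreover $G$ is stable, so (3) gives
$$s(G)\le D_2^2/2+1.$$
The sheaf $N=F_1/G$ is torsion-free with $c_1(N)=\pm(L-M)$. It is semistable by Lemma 5.1, and
$$\operatorname{rk}N=r_1-r_2,\qquad q(N)=r_1-r_2+s(G)-s_1.$$

Suppose $D_1=M$. By (6), $r_1-s_1\le s_2-r_2\le s(G)-r_2$. Therefore $q(N)\le2(s(G)-r_2)\le2\alpha$, contradicting Lemma 5.2(1).

So $D_1=L$. By (6) and (i), we have $r_1\le\alpha+1$ and $s(G)-s_1\le\beta$. Hence $\operatorname{rk}N\le\alpha$ and $q(N)\le\alpha+\beta$. Lemma 5.2(2) gives $\operatorname{rk}N=\alpha$. Thus $r_1=\alpha+1$ and $r_2=1$, and $B\cong A$ by (ii).

**Step 4: $F$ decomposable.** Write $F=F_1\oplus F_2$, with $D_1=L$ and $D_2=M$. Step 2 applies to the summands in either order, so
$$1\le r_1,s_1\le\alpha+1,\qquad1\le r_2,s_2\le\beta+1.\tag{7}$$

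For each of these finitely many numerical types, we count the curves that can arise. The curve $C$ is the degeneracy divisor of a subspace $V^*\subset H^0(F_1^*)\oplus H^0(F_2^*)$ of dimension $r_1+r_2$ and codimension $s_1+s_2$. The stable bundles $F_i$ move in moduli spaces whose dimensions are given by (3). We may work étale locally on these spaces, so that universal bundles exist.

Scaling $F_1$ defines a $\mathbb C^*$-action on the Grassmannian of such subspaces, and this action preserves the degeneracy divisor. A fixed subspace is a direct sum of subspaces of the two $H^0(F_i^*)$. Its degeneracy locus is either all of $S$ or a reducible curve. So the subspaces that give smooth curves have one-dimensional orbits.

The curves of a given type therefore form a family of dimension at most
$$\begin{aligned}&(2\alpha+2-2r_1s_1)+(2\beta+2-2r_2s_2)+(r_1+r_2)(s_1+s_2)-1\\&\qquad=2\alpha+2\beta+3+(r_1-r_2)(s_2-s_1).\end{aligned}$$
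Since $C$ is general, this number is at least $g=\alpha\beta+2\alpha+2\beta+4-k$. By (2), we get
$$(r_1-r_2)(s_2-s_1)>\alpha\beta-\alpha.$$

In view of (7) and $\alpha<\beta$, there are only two possibilities:
$$(r_1,s_1,r_2,s_2)=(\alpha+1,\,1,\,1,\,\beta+1)\quad\text{or}\quad(1,\,\alpha+1,\,\beta+1,\,1).$$
The second violates (6). The first gives $B\cong A$ by (ii). ∎

### 6.3. All line bundles

Let $C\in|H|$ be general. Suppose some $B\not\cong A,A^\dagger$ has non-injective Petri map. By Clifford's theorem, we may choose such a $B$ with $h^0(B)+h^1(B)$ maximal.

By Proposition 6.2, $B$ and $B^\dagger$ are not both base point free. Exchanging them if necessary, let $p$ be a base point of $B$. Then $\ker\mu_B\subset\ker\mu_{B(-p)}$, and $B(-p)$ has a larger value of $h^0+h^1$. By maximality, $B(-p)$ is $A$ or $A^\dagger$.

Accordingly, $\ker\mu_A$ contains a nonzero element of
$$H^0(A)\otimes H^0(A^\dagger(-p))\qquad\text{or}\qquad H^0(A(-p))\otimes H^0(A^\dagger).$$
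Both spaces consist of degenerate tensors, contradicting Proposition 6.1. So only $A$ and $A^\dagger$ have non-injective Petri map.

Now suppose a series $(B,V)$ puts $[C]$ in $GP^{r'}_{g,d'}$, with $d'\le g-1$. Since $A^\dagger$ has degree greater than $g-1$, we have $B\cong A$. Proposition 6.1 gives $V=H^0(A)$, so $(r',d')=(r,d)$. All the other loci are closed and miss $[C]$. Hence $GP_g=\mathcal M^r_{g,d}$ near $[C]$.

### 6.4. The codimension

Let $\mathcal W^r_d$ be the relative Brill–Noether scheme over a Kuranishi family of $C$. Its tangent space at $(C,A)$ has dimension $3g-3+\rho+\dim\ker\mu_1$, where
$$\mu_1:\ker\mu_A\to H^0(\omega_C^2),\qquad\sum v_i\otimes w_i\mapsto\sum w_i\,dv_i$$
is the Gaussian map [ACG, XXI.5]. We show that $\mu_1$ is injective.

Let $\phi=\sum v_i\otimes w_i\in\ker\mu_1$, and regard $v_i$ and $w_i$ as sections on $S$. Then $\sum v_iw_i=\lambda\tau$ for some $\lambda\in\mathbb C$. In local trivializations of $L$ and $M$, the form $\sum w_i\,dv_i$ pulls back to zero on $C$. Therefore
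$$\theta=\tau^{-1}\sum w_i\,dv_i$$
is a local section of $\Omega^1_S(\log C)$.

On an overlap, these sections differ by $\lambda\,d\log u$, where $u$ is the transition function of $L$. So $\lambda c_1(L)$ maps to zero in $H^1(\Omega_S^1(\log C))$. In the residue sequence
$$0\to\Omega^1_S\to\Omega^1_S(\log C)\to\mathcal O_C\to0,$$
the connecting map sends $1$ to a nonzero multiple of $c_1(H)$. This has two consequences: $\lambda c_1(L)\in\mathbb C\,c_1(H)$, and $H^0(\Omega^1_S(\log C))=0$.

The first consequence forces $\lambda=0$. Then $\theta$ is a global section, so $\theta=0$ by the second. Property (G) now gives $\phi=0$.

Thus $\mathcal W^r_d$ has dimension at most $3g-3-k$ at $(C,A)$. By §6.3, this is its only point over $[C]$. By properness, $\mathcal M^r_{g,d}$ has codimension at least $k$ at $[C]$. Steffen's theorem gives equality, and Theorem B is proved. ∎

**Remark.** The convention $d\le g-1$ in Theorem A cannot be dropped. For $C$ as above, a nonzero element of $\ker\mu_A$ determines an $a$-dimensional subspace of $H^0(A^\dagger)$, which puts $[C]$ in $GP^r_{g,2g-2-d}$. The Brill–Noether number of this locus is $g-a(2a-b)\ge0$, yet no divisor contained in $GP_g$ passes through $[C]$.

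## 7. Proofs of the corollaries

Call an integer $a\ge4$ a **witness** for $g$ if the least nonnegative residue $k$ of $-g$ modulo $a$ satisfies
$$2\le k\le a-2\qquad\text{and}\qquad g\ge(a-1)(a+k).\tag{8}$$
With $b=(g+k)/a$, the last inequality says that $k\le b-a+1$. So witnesses correspond exactly to admissible pairs, with $k=-\rho$. Note that:

$(*)$ If $a\ge4$ and $g\ge2(a-1)^2$, then $a$ is a witness unless $g\equiv0,\pm1\pmod a$.

### Proof of Corollary C

By Theorem B, $GP_g$ has pure codimension one if and only if $g$ has no witness. We find all such $g$.

*The range $g<50$.* Only $a=4,5,6$ can be witnesses.

| $a$ | genera for which $a$ is a witness |
|---|---|
| 4 | 18, 22, 26, 30, 34, 38, 42, 46 |
| 5 | 28, 32, 33, 37, 38, 42, 43, 47, 48 |
| 6 | 40, 45, 46 |

The remaining genera are those listed in the corollary.

*The range $50\le g<162$.* By $(*)$ for $a=4,5,6$, a genus without a witness is congruent modulo $60$ to one of $0,\pm1,\pm5,\pm11,\pm19,\pm24,\pm25,\pm29$. These genera are as follows.

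| a witness | genera |
|---|---|
| 7 | 60, 61, 79, 89, 95, 96, 101, 109, 115, 121, 131, 144, 145, 149, 151, 156 |
| 8 | 84, 85, 91, 125, 139, 155 |
| 9 | 120 |
| 11 | 161 |
| none | 55, 59, 65, 71, 119 |

For the last row, only $a\le10$ needs checking, since (8) requires $g\ge(a-1)(a+2)$.

*The range $162\le g<968$.* By $(*)$ for $a=6,8,9,10$, a genus without a witness is congruent modulo $360$ to one of $0,\pm1,\pm71,\pm89,\pm161$. Using $a=7$ leaves
$$449,\ 559,\ 631,\ 720,\ 721,\ 791,\ 881.$$
The first five have witness $11$, and the last two have witness $13$.

*The range $g\ge968$.* Put $N=\lfloor\sqrt{g/2}\rfloor+1\ge23$ and $\ell_N=\operatorname{lcm}(1,\dots,N)$. If $g$ has no witness, then $(*)$ shows that $\ell_N$ divides $g^3-g$. Hence $\ell_N<8N^6$. However,
$$\ell_{23}=5354228880>8\cdot24^6\qquad\text{and}\qquad\ell_{25}=5\ell_{23}>8\cdot33^6.$$
For $N\ge34$, Nair's bound [Na] gives $\ell_N\ge2^N>8N^6$. So every $g\ge968$ has a witness. ∎

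### Proof of Corollary D

The formula for $c(g)$ follows from Theorem B and Steffen's theorem. By (8), $g\ge(a-1)(a+k)\ge2(k+1)^2$, which gives the upper bound. If $g=2(k+1)^2$ with $k\ge2$, the bound is attained by $a=k+2$ and $b=2k+1$.

For the asymptotic statement, fix $0<\varepsilon<1/4$ and put $x=\sqrt{g/2}$. For a fixed integer $j\ne0$, the function $t\mapsto jg/t$ has second derivative of exact order $1/x$ on the interval $I=[(1-\varepsilon)x,\,x]$. Van der Corput's second derivative estimate [GK, Theorem 2.2] gives
$$\sum_{a\in I\cap\mathbb Z}e^{2\pi ijg/a}=O(x^{1/2}).$$
By Weyl's criterion, for large $g$ there is an integer $a\in I$ such that the fractional part $k/a$ of $-g/a$ lies in $[1-2\varepsilon,\,1-\varepsilon]$. This $a$ is a witness by $(*)$, and $k\ge(1-3\varepsilon)x$. ∎
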